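\documentclass[11pt]{article}

\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[ruled,vlined]{algorithm2e}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\neig}{\textsc{Neighbours}}
\newcommand{\leader}{\textsc{Leader}}
\newcommand{\explore}{\textsc{Explore}}
\newcommand{\can}{\textsc{Can}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Polynomial delay and polynomial space without a parent function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\DontPrintSemicolon

\begin{abstract}
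Motivated by the memory cost of enumeration algorithms, we study the traversal of implicitly given solution graphs. A graph search lists the solutions with polynomial delay but stores all of them. The usual remedy is \emph{Reverse Search}, which needs a parent function tailored to the problem. Brosse, Limouzy and Mary (2021) showed how to construct one from a prefix-closed ordering scheme. We prove that no parent function is needed when the moves between solutions can be undone: \emph{every} undirected solution graph of polynomial degree and polynomial diameter can be listed, without repetition, with polynomial delay and polynomial space. The algorithm is randomised, and misses a solution only with exponentially small probability.

The method is to cut the solution graph into closed trails by hashing, and to show that the trails through one fixed solution meet all the others. It applies to graphs in which no efficient way of finding paths is known. We obtain polynomial delay and polynomial space for molecular isomers up to isomorphism, for the elements and the orbits of matrix groups, and for supersingular elliptic curves.
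\end{abstract}

\section{Introduction}\label{sec:intro}

Many enumeration algorithms follow the same plan. One defines a move that turns a solution into a few other solutions, one proves that every solution can be reached from an initial one, and one traverses the resulting \emph{solution graph}, also called the supergraph. Minimal feedback sets \cite{SS02}, many families of maximal subgraphs \cite{CU19} and minimal chordal completions \cite{BLM21} are listed in this way.

The number $N$ of solutions is usually exponential in the size of the input. Following Johnson \emph{et al.}\ \cite{JYP88}, an algorithm has \emph{polynomial delay} if the time before the first output, between two outputs, and after the last output is polynomial in the size of the input. Its total running time is then linear in $N$. A search of the solution graph has polynomial delay as soon as the neighbours of a solution can be computed in polynomial time. However, it must remember where it has been, so its space is also linear in $N$. Whether this memory can be saved is a recurring question of the area \cite{Str23}.

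The standard answer is the Reverse Search of Avis and Fukuda \cite{AF96}. It requires a \emph{parent function}, computable in polynomial time, whose iteration leads from any solution to a fixed one. Finding such a function can be much harder than proving that the graph is connected. For Proximity Search, Conte \emph{et al.}\ \cite{CGMUV22} obtained one for commutable set systems with a prefix-closed ordering scheme. Brosse, Limouzy and Mary \cite{BLM21} then removed the commutability assumption by their canonical path reconstruction. All these results rest on the ability to navigate in the solution graph. For isomorphism classes of graphs or orbits of groups this ability is often missing, and for isogeny graphs the hardness of navigation is a cryptographic assumption.

Without a parent function, the known general methods lose a factor of $N$. Suppose that the solution graph is undirected, with polynomial degree and diameter. A random walk then visits all solutions within $N$ times a polynomial number of steps \cite{CRRST96}, and it can be replayed in polynomial space \cite{Nis92}. But replaying the walk to decide whether a solution is new makes the total time quadratic in $N$. With so little memory, the time bounds of the connectivity algorithms of \cite{Kos13,Rei08} are no better. In a related direction, Goldberg \cite{Gol93} showed that access to random solutions alone does not give polynomial delay in polynomial space, and Capelli and Strozecki \cite{CS19} reached polynomial space from a sampler by allowing repetitions.

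We show that this factor of $N$ can be removed. Our main result is the following theorem.

\begin{theorem}\label{thm:main}
Let $\cG$ be an undirected graph whose vertices are words of $n$ bits. It is given by one vertex $r$, by a function $\neig$ that returns the neighbours of a vertex, and by integers $\Delta$ and $R$ such that all degrees are at most $\Delta$ and all vertices are at distance at most $R$ from $r$. There is a randomised algorithm with the following properties.
\begin{enumerate}
\item Its delay and its space are polynomial in $n$, $\Delta$, $R$ and the running time of $\neig$.
\item It outputs only vertices of $\cG$, and none of them twice.
\item With probability at least $1-2^{-n}$, it outputs all the vertices of $\cG$.
\end{enumerate}
\end{theorem}

The first two properties hold for every outcome of the random choices, and the error in the third can be made smaller by padding the words. No random oracle and no cryptographic assumption is used. The short paths to $r$ only have to exist: the algorithm never needs to find them. Thus, for reversible moves, a polynomial bound on the diameter is already a proof of polynomial delay and polynomial space.

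The theorem does not contain the results of \cite{BLM21,CGMUV22}, which are deterministic and concern directed graphs whose in-degrees may be exponential. Also, our polynomials have large degree, and we have not tried to lower it.

\bigskip
Let us describe the method and its sources. We replace each edge of $\cG$ by many parallel edges, and pair up the edges at each vertex by hashing. This cuts the graph into closed trails, which can be followed without memory. We then prove that every vertex lies on a trail through $r$. For this, we view the pairing at a vertex as a random form of Gaussian elimination, in the spirit of Kyng and Sachdeva \cite{KS16}, and show that it nearly preserves effective resistances. The analysis uses the random walk description of Schur complements (see \cite{DGGP19}) and the matrix moment argument of Huang and Tropp \cite{HT21}. Bounded independence was used to preserve Laplacians by Doron \emph{et al.}\ \cite{DMVZ20}, and hashing by levels was used to imitate long walks by Chen \emph{et al.}\ \cite{CJWW22}. Finally, to avoid repetitions we arrange the trails in a forest, using the cycle leaders of Fich, Munro and Poblete \cite{FMP95}.

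\bigskip
Section~\ref{sec:prelim} fixes the notation and recalls the facts we use. Section~\ref{sec:delay} gives a polynomial delay algorithm, assuming access to a suitable pairing. Section~\ref{sec:space} shows that such a pairing can be stored in polynomial space, which proves Theorem~\ref{thm:main}. Section~\ref{sec:general} applies the theorem to several families of problems.

\section{Definitions and preliminary results}\label{sec:prelim}

Throughout, $\cG$, $r$, $n$, $\Delta$ and $R$ are as in Theorem~\ref{thm:main}, $V$ is the vertex set of $\cG$, and $N=|V|\le 2^n$. We assume that $n,R\ge1$, that $\Delta$ is a power of two, and that neighbours are returned in lexicographic order. Logarithms are in base two.

Let $d$ be even. A \emph{dart} on a set $U$ is a pair $(w,i)\in U\times[d]$, and it is said to be \emph{at} $w$. A \emph{$d$-regular multigraph} $G$ on $U$ is an involution $\tau$ without fixed points on the darts. Its edges are the pairs $\{x,\tau(x)\}$, so loops and parallel edges are allowed. A dart $x$ is also read as an oriented edge, whose \emph{tail} is the vertex of $x$ and whose \emph{head} is the vertex of $\tau(x)$. At each step, the \emph{random walk} on $G$ follows a uniformly chosen dart at the current vertex.

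For $h\in\mathbb{R}^U$ and an edge or dart $e$ with ends $a,b$, we write $(\nabla_e h)^2=(h(a)-h(b))^2$. The \emph{Laplacian} $L_G$ is defined by $h^\top L_Gh=\sum_e(\nabla_eh)^2$, the sum being over the edges. The \emph{effective resistance} between distinct vertices $a,b$ is defined by
\[
1/\Res_G(a,b)=\min\{h^\top L_Gh : h(a)-h(b)=1\}.
\]
It is finite exactly when $a$ and $b$ are connected. For symmetric matrices, $A\preceq B$ means that $B-A$ is positive semidefinite.

Let $G$ be connected and $\emptyset\ne C\subseteq U$. The \emph{harmonic extension} of $y\in\mathbb{R}^C$ is the function $h$ whose value at $w$ is the expected value of $y$ at the first vertex of $C$ on the random walk from $w$. It minimises $h^\top L_Gh$ among the extensions of $y$. The \emph{Schur complement} $S$ of $G$ on $C$ is defined by $y^\top Sy=h^\top L_Gh$. It is positive definite on the space $\mathbf{1}^\perp$ of vectors with sum zero, and its powers are always taken on that space. We use two classical facts \cite[Chapter~2]{LP16}.
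\begin{itemize}
\item[(E1)] For distinct $a,b\in C$, we have $1/\Res_G(a,b)=\min\{y^\top Sy: y(a)-y(b)=1\}$. Equivalently, $\Res_G(a,b)=\|S^{-1/2}(\mathbf{e}_a-\mathbf{e}_b)\|^2$.
\item[(E2)] From any starting vertex, the expected number of visits of the random walk to $w\neq r$ before it reaches $r$ is at most $d\cdot\Res_G(w,r)$.
\end{itemize}

Let $\sigma=(\sigma_w)_{w\in F}$ be a family in which $\sigma_w$ is a perfect matching of the $d$ darts at $w$. A \emph{switch} $\xi$ consists of a vertex $w\in F$ and an unordered pair of distinct darts at $w$. We write $\sigma^\xi$ for the family obtained by exchanging these two darts in $\sigma_w$. The random transposition walk on the permutations of $[d]$ has spectral gap $2/d$ \cite{DS81}. A uniform matching is the image of a fixed one under a uniform permutation, and the variance is subadditive over independent coordinates. This gives the following Poincar\'e inequality.

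\begin{theorem}[\cite{DS81}]\label{thm:poincare}
If the matchings $\sigma_w$ are uniform and independent, then every real function $\varphi$ satisfies
\[
\Var\varphi(\sigma)\le\frac1{2d}\sum_\xi\E\big(\varphi(\sigma^\xi)-\varphi(\sigma)\big)^2 .
\]
\end{theorem}

Finally, a random function is \emph{$k$-wise independent} if its values at any $k$ distinct points are uniform and independent. A procedure that reads at most $k$ of its values, even adaptively, behaves exactly as it would on a uniformly random function.

\section{Enumeration along closed trails: polynomial delay}\label{sec:delay}

In this section we reduce Theorem~\ref{thm:main} to the construction of two functions on the solutions. Section~\ref{sec:tours} defines them, together with the trails they induce. Section~\ref{sec:algo} presents the algorithm.

\subsection{Tours, leaders and anchors}\label{sec:tours}

Let $m\ge2$ be a power of two, to be fixed in Section~\ref{sec:space}, and let $d=\Delta m$. We form a $d$-regular multigraph $G_0$ on $V$ by taking $m$ copies of each edge of $\cG$ and adding loops. Formally, identify $[d]$ with $[\Delta]\times[m]$. If $u$ is the $i$th neighbour of $w$ and $w$ is the $j$th neighbour of $u$, then $\tau(w,i,c)=(u,j,c)$. The darts $(w,i,c)$ with $i>\deg(w)$ are paired into loops in a fixed way. Thus $\tau$ can be evaluated with two calls to $\neig$. Let $X=V\times[d]$ be the set of darts.

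A \emph{transition system} $\sigma$ gives a perfect matching $\sigma_w$ of the darts at each vertex $w$. We regard it as an involution on $X$. The permutation $\pi=\sigma\circ\tau$ follows an edge and then leaves by the matched dart. Its inverse is $\tau\circ\sigma$. The cycles of $\pi$ are called \emph{tours}, and a tour is \emph{rooted} if it contains a dart at $r$.

For each dart $x$ at $r$ in turn, write down $x,\pi(x),\pi^2(x),\dots$, stopping just before the next dart at $r$. The concatenation of these $d$ sequences is the \emph{root walk}. It contains each dart of each rooted tour exactly once.

A \emph{marking} $\mu$ chooses one \emph{marked} dart $(w,\mu(w))$ at each vertex $w$. A vertex will be output when its marked dart is met.

\begin{definition}
The system $\sigma$ is \emph{covering} if every vertex has a dart on a rooted tour. The marking $\mu$ is \emph{dense} if among any $d^3$ consecutive darts of the root walk, at least one is marked.
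\end{definition}

Even when $\sigma$ is covering, a marked dart may lie on a tour that is not rooted. We cannot simply mark another dart, since telling whether a tour is rooted may take about $N$ steps. We shall therefore visit the other tours as well.

Order the darts totally, with the darts at $r$ first and the others in lexicographic order. The \emph{leader} of a non-rooted tour is its smallest dart. Rooted tours have no leader. The test $\leader(z)$ answers no if $z$ is at $r$. Otherwise it compares $z$ with $\pi(z),\pi^{-1}(z),\pi^2(z),\pi^{-2}(z),\dots$, and answers no as soon as it meets a smaller dart. If $\pi^j(z)=z$ occurs first, then $z$ is a leader and its tour has length $j$.

We call \emph{step} an evaluation of $\pi$, $\pi^{-1}$ or $\mu$, or an elementary operation on darts or counters. The next lemma is the argument of \cite{FMP95}.

\begin{lemma}\label{lem:leader}
Running $\leader(z)$ once for every dart $z$ takes $O(|X|\log|X|)$ steps in total.
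\end{lemma}

\begin{proof}
Consider a tour of length $\lambda$. For a dart $z$ on it, let $j_z$ be the distance along the tour to the nearest smaller dart, with $j_z=\lambda$ if there is none. The test takes $O(j_z)$ steps. For $0\le j<\lambda$, two darts with $j_z>j$ are more than $j$ apart, so there are at most $\lambda/(j+1)$ such darts. Hence $\sum_z j_z\le\sum_{j<\lambda}\lambda/(j+1)=O(\lambda\log(2\lambda))$.
\end{proof}

Let $Z$ be a non-rooted tour whose leader is at $w$. The \emph{anchor} of $Z$ is the first dart $y$ at $w$ such that the sequence $\pi(y),\dots,\pi^{2|Z|}(y)$ contains a dart at $r$ or does not contain $y$. It is found, or seen not to exist, in $O(d|Z|)$ steps.

\begin{lemma}\label{lem:anchor}
The tour of the anchor of $Z$ is rooted or has length more than $2|Z|$. If $\sigma$ is covering, then every non-rooted tour has an anchor.
\end{lemma}

\begin{proof}
The first statement is immediate. For the second, let $y$ be a dart at $w$ on a rooted tour. If the sequence contains $y$, then it contains the whole tour of $y$, and so a dart at $r$. Hence $y$ satisfies the condition.
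\end{proof}

\subsection{Polynomial delay algorithm}\label{sec:algo}

Algorithm~\ref{alg:main} runs two processes. The fast one follows the root walk and keeps the delay small. The slow one visits the non-rooted tours. The number $W$ is given by Lemma~\ref{lem:slow} below.

\begin{algorithm}[ht]
\SetKwProg{Fn}{Function}{:}{}
\SetKwProg{Proc}{Process}{:}{}
\Fn{$\explore(y)$}{
  \ForEach{dart $z$ at the same vertex as $y$}{
    \If{$\leader(z)$ and $y$ is the anchor of the tour of $z$}{
      \ForEach{dart $x$ of the tour of $z$}{
        output the vertex of $x$ if $x$ is marked\;
        $\explore(x)$\;
      }
    }
  }
}
\BlankLine
\Proc{\textsc{Slow}}{
  \lForEach{dart $y$ of the root walk}{$\explore(y)$}
}
\BlankLine
\Proc{\textsc{Fast} \textup{(main program)}}{
  \ForEach{dart $x$ of the root walk}{
    output the vertex of $x$ if $x$ is marked\;
    resume \textsc{Slow} for $W$ steps, unless it has finished\;
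    stop everything if the last $d^3$ darts of this loop were unmarked\;
  }
}
\caption{Enumeration from a transition system and a marking}\label{alg:main}
\end{algorithm}

\begin{lemma}\label{lem:slow}
When run to completion, \textsc{Slow} calls $\explore$ at most once on each dart, and exactly once if $\sigma$ is covering. Its recursion depth is $O(n+\log d)$. It takes at most $WN$ steps, where $W=O(d^3(n+\log d))$.
\end{lemma}

\begin{proof}
Rooted tours have no leader, so the darts on them receive exactly one call, from the main loop of \textsc{Slow}. A non-rooted tour $Z$ is scanned once for each call on its anchor, and at no other time. The first statement follows from Lemma~\ref{lem:anchor}, by induction on decreasing $|Z|$.

In a chain of nested calls, the lengths of the non-rooted tours are more than halved each time. The depth is therefore $O(\log|X|)$, and $|X|=Nd\le2^nd$.

There are at most $d$ calls at each vertex. So $\leader$ is run at most $d$ times on each dart, which costs $O(d|X|\log|X|)$ by Lemma~\ref{lem:leader}. The anchor of each tour $Z$ is computed at most $d$ times, which costs $O(d^2|Z|)$. The scans cost $O(|X|)$. The total is $O(Nd^3(n+\log d))$.
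\end{proof}

\begin{theorem}\label{thm:delay}
For any $\sigma$ and $\mu$, Algorithm~\ref{alg:main} outputs distinct vertices of $\cG$, has a delay of $O(d^3W)$ steps, and stores $O(n+\log d)$ darts and counters. If $\sigma$ is covering and $\mu$ is dense, then it outputs all the vertices.
\end{theorem}

\begin{proof}
A vertex has one marked dart. If this dart is on a rooted tour, only \textsc{Fast} can output the vertex, and otherwise only \textsc{Slow} can. Each does so at most once. Within $d^3$ iterations, \textsc{Fast} makes an output or stops, which bounds the delay. The bound on the space follows from the recursion depth.

If $\mu$ is dense, then \textsc{Fast} completes the root walk. If $\sigma$ is covering, this walk has at least $N$ darts. So \textsc{Slow} is granted at least $WN$ steps and finishes, having scanned every non-rooted tour.
\end{proof}

Covering systems exist, since an Euler tour of $G_0$ gives one. But storing an Euler tour takes exponential space, and computing it is no easier than the problem we started with.

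\section{Polynomial space}\label{sec:space}

We now construct a covering system that is described by polynomially many bits and is chosen without looking at $\cG$. The difficulty is that a tour can be exponentially long, so bounded independence cannot be applied to it directly. Instead, we divide the vertices into $O(n)$ levels, each with its own hash function, and we fix the matchings one level at a time. Once the lower levels are fixed, their vertices can be bypassed. In the graph that remains, a trail crosses the next level in polynomially many moves, apart from a negligible part.

The parameters are
\[
s=4n+9,\qquad K=2n+3,\qquad \varepsilon=\frac1{2K},\qquad \kappa=4\Delta R,\qquad t=2s^3\kappa,\qquad \ell=\frac{160t^2}{\varepsilon}.
\]
Let $m$ be the least power of two that is at least $2^{12}Rs^2\ell^3/\varepsilon^2$. Put $d=\Delta m$, $\rho=4R/m$ and $k=d^2$. Then $d$ is polynomial in $n,\Delta,R$, the integer $s$ is odd, and
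\begin{equation}\label{eq:par}
d\rho=\kappa,\qquad \frac{2\ell^3}{d}\le\frac\varepsilon4,\qquad \frac{256s^2\ell^2\rho}{\varepsilon^2}\le\frac14,\qquad k\ge2s\ell .
\end{equation}

For $1\le i\le K$, let $g_i:\{0,1\}^n\to\{0,1\}$ be $k$-wise independent. Let $M_i$ be a $k$-wise independent function from $\{0,1\}^n$ to the perfect matchings of $[d]$. Let $\mu:\{0,1\}^n\to[d]$ be $k$-wise independent as well. These $2K+1$ functions are independent of one another. The \emph{level} of $w$ is the least $i$ with $g_i(w)=0$, or $K$ if there is none. We set
\[
\sigma_w=M_{\mathrm{level}(w)}(w).
\]

\subsection{Eliminating one level}

Let $G$ be a $d$-regular multigraph on $U$ with involution $\tau$. Let $F\subsetneq U$ and $C=U\setminus F$, and let $\sigma$ give a matching at each vertex of $F$. Link two darts if they are paired by $\tau$ or by $\sigma$. A dart at $F$ has two links and a dart at $C$ has one, so the components are cycles and paths. We call these paths \emph{segments}. A segment is a trail of $G$ with both ends in $C$ and all inner vertices in $F$. Its \emph{length} is its number of edges. Pairing the two end darts of every segment defines a $d$-regular multigraph $G'$ on $C$. We say that $G'$ is obtained by \emph{eliminating $F$ along $\sigma$}.

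\begin{proposition}\label{prop:level}
Let $G$ be a $d$-regular multigraph on $U\subseteq\{0,1\}^n$ in which all effective resistances are at most $\rho$, and let $r,v\in U$ be distinct. Let $g$ and $M$ be independent and distributed as $g_i$ and $M_i$. Let $G'$ be obtained by eliminating
\[
F=\{w\in U\setminus\{r,v\}: g(w)=0\}
\]
along the matchings $M(w)$. With probability at least $1-2^{n+3-s}$, all distinct $a,b\in U\setminus F$ satisfy
\[
\Res_{G'}(a,b)\le \Res_G(a,b)/(1-\varepsilon).
\]
\end{proposition}

The proof takes four lemmas, in which $G$, $r$ and $v$ are as in the proposition and $C=U\setminus F$. Call $F$ \emph{thin} if, from every vertex, the random walk visits $C$ within $t$ steps with probability at least $1/2$.

\begin{lemma}\label{lem:thin}
The set $F$ is thin with probability at least $1-2^{n+2-s}$.
\end{lemma}

\begin{proof}
By (E2) and \eqref{eq:par}, the walk leaves any set of fewer than $s$ vertices that avoids $r$ in expected time at most $s\kappa$. So, from any start, the expected time until it has visited $r$ or $s$ distinct vertices is at most $s^2\kappa$. By Markov's inequality, this happens within $2s^2\kappa$ steps with probability at least $1/2$. Making $s$ consecutive attempts, it happens within $t$ steps with probability at least $1-2^{-s}$.

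A fixed walk that visits $r$ or $s$ distinct vertices is contained in $F$ with probability at most $2^{-s}$ over $g$. Hence, for a fixed start, the probability of staying in $F$ for $t$ steps has expectation at most $2^{1-s}$ over $g$. It exceeds $1/2$ with probability at most $2^{2-s}$. A union bound over the starting vertices concludes.
\end{proof}

From now on, $F$ is a fixed thin set and $S$ is the Schur complement of $G$ on $C$. A segment is \emph{short} if its length is at most $\ell$. To a segment $P$ with ends $a,b$ we associate the matrix
\[
A_P=S^{-1/2}(\mathbf{e}_a-\mathbf{e}_b)(\mathbf{e}_a-\mathbf{e}_b)^\top S^{-1/2},
\]
which acts on $\mathbf{1}^\perp$. By (E1), it satisfies $0\preceq A_P^2\preceq\rho A_P$. Let
\[
f(\sigma)=\sum_{P\text{ short}}A_P,\qquad\text{so that}\qquad f(\sigma)\preceq S^{-1/2}L_{G'}S^{-1/2}.
\]
Our goal is to show that $f(\sigma)\succeq(1-\varepsilon)I$ with high probability.

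For a unit vector $z\in\mathbf{1}^\perp$, let $h$ be the harmonic extension of $S^{-1/2}z$. We call $h$ the \emph{potential} of $z$. It satisfies
\begin{equation}\label{eq:pot}
\sum_{e}(\nabla_eh)^2=1\qquad\text{and}\qquad z^\top A_Pz=(h(a)-h(b))^2 .
\end{equation}
In the next three lemmas, expectations refer to matchings $\sigma_w$, $w\in F$, that are uniform and \emph{fully} independent.

\begin{lemma}\label{lem:mean}
We have $\E f\succeq(1-\varepsilon/2)I$.
\end{lemma}

\begin{proof}
Let $h$ be the potential of a unit vector $z$. A \emph{passage} is an oriented walk $\omega=(x_1,\dots,x_j)$ of $j\ge1$ darts, from a vertex $a_\omega\in C$ to a vertex $b_\omega\in C$, with all inner vertices in $F$. Write $|\omega|=j$ and $p(\omega)=d^{-(j-1)}$. Then
\begin{align*}
1=h^\top L_Gh&=\sum_{x}h(\mathrm{tail}\,x)\big(h(\mathrm{tail}\,x)-h(\mathrm{head}\,x)\big)\\
&=\sum_\omega p(\omega)\,h(a_\omega)\big(h(a_\omega)-h(b_\omega)\big)
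=\frac12\sum_\omega p(\omega)\big(h(a_\omega)-h(b_\omega)\big)^2 .
\end{align*}
Indeed, the darts at a vertex of $F$ contribute zero in total, since $h$ is harmonic there. For a dart at $C$, we expand the value of $h$ at its head along the random walk. The last equality holds because $p$ is invariant under reversal.

Call a passage \emph{good} if its length is at most $\ell$ and it uses no edge twice, and \emph{bad} otherwise. A good passage is an oriented segment exactly when $j-1$ prescribed disjoint pairs of darts are matched by $\sigma$. A uniform matching of $d$ darts contains $c$ prescribed disjoint pairs with probability $1/((d-1)(d-3)\cdots(d-2c+1))\ge d^{-c}$. So a good passage is an oriented short segment with probability at least $p(\omega)$. By \eqref{eq:pot}, it remains to show that bad passages contribute at most $\varepsilon/2$ to the last sum above.

By the Cauchy--Schwarz inequality, their contribution is at most
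\[
\frac12\sum_{\omega\text{ bad}}p(\omega)\,|\omega|\sum_{i}(\nabla_{x_i}h)^2
=\frac12\sum_x(\nabla_xh)^2\,\beta(x),
\qquad\text{where}\quad
\beta(x)=\sum_{\substack{(\omega,i):\ x_i=x,\\ \omega\text{ bad}}}p(\omega)\,|\omega| .
\]
Since $\frac12\sum_x(\nabla_xh)^2=1$, it suffices to prove that $\beta(x)\le\varepsilon/2$ for every dart $x$.

The weights $p(\omega)$ form a probability distribution on the pairs $(\omega,i)$ with $x_i=x$. It is obtained by running independent random walks from the head and from the tail of $x$ until they reach $C$. Let $T_1,T_2$ be their lengths. As $F$ is thin, each is dominated by $t$ times a geometric variable of mean $2$, and so has second moment at most $6t^2$. Hence $|\omega|=1+T_1+T_2$ has second moment at most $3(1+12t^2)\le39t^2$. The passages longer than $\ell$ thus contribute at most $39t^2/\ell\le\varepsilon/4$ to $\beta(x)$.

Now reveal the edges of the two walks one at a time. While fewer than $\ell$ edges are known, the next one repeats a known edge with probability at most $2\ell/d$. So the bad passages of length at most $\ell$ have probability at most $2\ell^2/d$. They contribute at most $2\ell^3/d\le\varepsilon/4$ to $\beta(x)$.
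\end{proof}

\begin{lemma}\label{lem:switch}
For every $\sigma$, we have $\sum_\xi\big(f(\sigma^\xi)-f(\sigma)\big)^2\preceq32\rho\ell^2d\,I$.
\end{lemma}

\begin{proof}
Let $\xi$ exchange the darts $x$ and $y$. If they are matched together, nothing changes. Otherwise the two pairs formed by $Q_\xi=\{x,\sigma(x),y,\sigma(y)\}$ are replaced by two other pairs. At most two segments disappear and at most two appear. Let $\mathcal{P}_\xi$ be the set of short segments among them. The difference $f(\sigma^\xi)-f(\sigma)$ is a signed sum of at most four matrices $A_P$, so
\[
\big(f(\sigma^\xi)-f(\sigma)\big)^2\preceq4\sum_{P\in\mathcal{P}_\xi}A_P^2\preceq4\rho\sum_{P\in\mathcal{P}_\xi}A_P .
\]

For a dart $u$ at $F$, let $B(u)$ be the set of the first $\ell$ edges of the trail that leaves by $u$ and follows $\sigma$, stopped when it reaches $C$. Cut a segment of $\mathcal{P}_\xi$ at the pairs that were removed or added. Each piece starts at a dart of $Q_\xi$ and follows unchanged pairs. So all the edges of the segment lie in the sets $B(u)$ with $u\in Q_\xi$. Moreover, an edge lies on at most one old segment and at most one new segment. If $h$ is the potential of a unit vector $z$, then \eqref{eq:pot} and the Cauchy--Schwarz inequality give
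\[
\sum_{P\in\mathcal{P}_\xi}z^\top A_Pz\le2\ell\sum_{u\in Q_\xi}\ \sum_{e\in B(u)}(\nabla_eh)^2 .
\]
A dart belongs to $Q_\xi$ for at most $2d$ switches $\xi$. An edge belongs to $B(u)$ for at most $2\ell$ darts $u$, as one sees by following the trail from that edge in both directions. Summing over $\xi$, the right-hand side is thus at most $2\ell\cdot2d\cdot2\ell=8\ell^2d$. Multiplying by $4\rho$ gives the result.
\end{proof}

The next proof is the argument of Huang and Tropp \cite{HT21}, written out for our setting.

\begin{lemma}\label{lem:moment}
We have $\E\tr(f-\E f)^{2s}\le2^n(64s^2\ell^2\rho)^s$.
\end{lemma}

\begin{proof}
Let $A,B$ be symmetric matrices with eigenvalues $a_i,b_j$ and orthonormal eigenvectors $u_i,v_j$. By the mean value theorem,
\begin{align}
\tr(A^s-B^s)^2&=\sum_{i,j}(a_i^s-b_j^s)^2\langle u_i,v_j\rangle^2
\le s^2\sum_{i,j}(a_i-b_j)^2(a_i^{2s-2}+b_j^{2s-2})\langle u_i,v_j\rangle^2\notag\\
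&=s^2\tr\big[(A-B)^2(A^{2s-2}+B^{2s-2})\big].\label{eq:chain}
\end{align}

Let $\sigma'$ be an independent copy of $\sigma$, and let $Y=f(\sigma)-f(\sigma')$. Since $A\mapsto\tr A^{2s}$ is convex, $\E\tr(f-\E f)^{2s}\le\E\tr Y^{2s}$. Since $s$ is odd and $Y$ is distributed as $-Y$, we have $\E Y^s=0$. So $\E\tr Y^{2s}$ is the sum of the variances of the entries of $Y^s$.

We apply Theorem~\ref{thm:poincare} to each entry. Here $\xi$ ranges over the switches of both copies, and $Y_\xi$ is the value of $Y$ after the switch. We get
\[
\E\tr Y^{2s}\le\frac1{2d}\sum_\xi\E\tr(Y_\xi^s-Y^s)^2
\le\frac{s^2}{d}\,\E\tr\Big[Y^{2s-2}\sum_\xi(Y_\xi-Y)^2\Big]
\le64s^2\ell^2\rho\ \E\tr Y^{2s-2}.
\]
The second inequality uses \eqref{eq:chain} and the fact that $(Y,Y_\xi)$ is distributed as $(Y_\xi,Y)$. The third uses Lemma~\ref{lem:switch} for each copy. The dimension is at most $2^n$, so H\"older's inequality gives $\E\tr Y^{2s-2}\le2^{n/s}(\E\tr Y^{2s})^{1-1/s}$. The result follows.
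\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:level}]
Fix $g$ such that $F$ is thin, and let $\bar f$ be the mean of $f$ under fully independent matchings.

The matrix $f$ is half the sum, over the darts $x$ at $C$, of a term which is $A_P$ if the segment $P$ starting at $x$ is short, and zero otherwise. Each term is determined by reading at most $\ell$ matchings adaptively. So $\tr(f-\bar f)^{2s}$ is a linear combination of functions, each of which is determined by reading at most $2s\ell\le k$ matchings. Its expectation is therefore the same when $\sigma_w=M(w)$ as under full independence.

By Lemma~\ref{lem:moment}, Markov's inequality and \eqref{eq:par},
\[
\Pr\big[\|f-\bar f\|>\varepsilon/2\big]\le2^n\left(\frac{256s^2\ell^2\rho}{\varepsilon^2}\right)^s\le2^{n-2s}.
\]
Outside this event, Lemma~\ref{lem:mean} gives $f\succeq(1-\varepsilon)I$, and so $L_{G'}\succeq(1-\varepsilon)S$. The bound on the resistances follows from (E1). Together with Lemma~\ref{lem:thin}, the probability of failure is at most $2^{n+2-s}+2^{n-2s}\le2^{n+3-s}$.
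\end{proof}

\subsection{Proof of the main theorem}

\begin{lemma}\label{lem:covering}
The system $\sigma$ is covering with probability at least $1-2^{-n-2}$.
\end{lemma}

\begin{proof}
Fix $v\in V\setminus\{r\}$. For $1\le i\le K$, let $G_i$ be obtained from $G_{i-1}$ by eliminating, along $M_i$, its vertices $w\notin\{r,v\}$ with $g_i(w)=0$. These vertices have level $i$, so the matchings used are those of $\sigma$. The multigraph $G_{i-1}$ is independent of $g_i$ and $M_i$.

Any two vertices of $G_0$ are joined by a path of length at most $2R$ whose edges have multiplicity $m$. So all resistances in $G_0$ are at most $2R/m=\rho/2$. Since $(1-\varepsilon)^K\ge1/2$, we can apply Proposition~\ref{prop:level} $K$ times in succession. Except with probability $K2^{n+3-s}$, all resistances in $G_K$ are at most $\rho$, and in particular $G_K$ is connected. Since $K\le2^{n+2}$, this holds for all choices of $v$ except with probability $2^nK2^{n+3-s}\le2^{-n-4}$.

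Except with probability $2^{n-K}=2^{-n-3}$, every vertex $w$ has some $g_i(w)=0$. Then $G_K$ has only the two vertices $r$ and $v$, and so it has an edge between them. This edge unfolds into a trail of $G_0$ from $r$ to $v$ that follows $\sigma$ at every inner vertex. The tour of its first dart is rooted and contains a dart at $v$.
\end{proof}

\begin{lemma}\label{lem:dense}
The marking $\mu$ is dense with probability at least $1-2^{-n-2}$.
\end{lemma}

\begin{proof}
Fix $\sigma$, which is independent of $\mu$. Any $d^3$ consecutive darts of the root walk are distinct, so $d^2=k$ of them are at different vertices. None of these is marked with probability $(1-1/d)^{d^2}\le e^{-d}$. There are at most $2^nd$ starting positions, and $2^nde^{-d}\le2^{-n-2}$ by the choice of $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to implement the random functions. Let $b$ be the least integer of the form $2\cdot3^j$ with $b\ge d\log d+3n+5$. We represent the field with $2^b$ elements by the irreducible polynomial $x^b+x^{b/2}+1$, and we view words of $n$ bits as elements of it. A random polynomial of degree less than $k$ over this field is a $k$-wise independent function with $b$-bit values. We draw one such polynomial for each of the $2K+1$ functions. As $d$ is a power of two, the values of $g_i$ and $\mu$ can be read off from the bits.

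Let $D=(d-1)(d-3)\cdots1\le d^d$ be the number of perfect matchings of $[d]$. For $M_i$, we reduce the $b$-bit value modulo $D$ and decode the result in mixed radix. This is slightly biased. For the analysis only, whenever the value is at least $D\lfloor2^b/D\rfloor$, replace the matching by a fresh uniform one. The resulting functions are exactly $k$-wise independent. They agree everywhere with the implemented ones, except with probability $K2^nD/2^b\le2^{-n-3}$.

Thus $\sigma$ and $\mu$ are stored in polynomial space, and a step takes polynomial time. We run Algorithm~\ref{alg:main}. Theorem~\ref{thm:delay} gives the first two properties for every choice of the polynomials. By Lemmas~\ref{lem:covering} and~\ref{lem:dense}, all vertices are output except with probability $2^{-n-2}+2^{-n-2}+2^{-n-3}<2^{-n}$.
\end{proof}

\section{Reversible moves: a general approach}\label{sec:general}

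In this section, a set is \emph{efficiently listable} if a randomised algorithm lists it without repetition, with polynomial delay and polynomial space, and misses an element only with exponentially small probability. By Theorem~\ref{thm:main}, it is enough to give one element and a symmetric neighbouring function, both computable in polynomial time, and to bound the diameter by a polynomial. For instance, this covers the states of any rapidly mixing reversible Markov chain whose transitions can be listed in polynomial time and for which one state is known.

We first return to Proximity Search \cite{CU19}. In that framework, the solutions are the maximal sets of a set system on a ground set $\mathcal{U}$, and each solution has an ordering. The proximity of $F$ to $F^*$ is the length of the longest prefix of $F^*$ contained in $F$. A polynomial-time function $\neig$ is \emph{proximity searchable} if every solution $F\ne F^*$ has a neighbour with larger proximity to $F^*$. The next corollary needs neither commutability nor a prefix-closed ordering.

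\begin{corollary}
Suppose that $\neig$ is proximity searchable, that one solution can be found in polynomial time, and that the set $\{F':F\in\neig(F')\}$ can be computed in polynomial time for every solution $F$. Then the solutions are efficiently listable.
\end{corollary}

\begin{proof}
Forget the orientation of the arcs. The neighbours in the resulting graph can be computed in polynomial time. The proximity to a target can increase at most $|\mathcal{U}|$ times, so the diameter is at most $|\mathcal{U}|$.
\end{proof}

The hypotheses of Theorem~\ref{thm:main} are preserved when symmetric solutions are identified. This is not true of a parent function, which usually depends on the labels.

\begin{corollary}\label{cor:quotient}
Let a group act by automorphisms on a graph $\cG$ as in Theorem~\ref{thm:main}, with $\Delta$, $R$ and the running time of $\neig$ polynomial. Let $\can$ be a polynomial-time function that sends all the vertices of each orbit to one vertex of that orbit. Then the set of these representatives is efficiently listable.
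\end{corollary}

\begin{proof}
Define the neighbours of a representative $w$ to be the vertices $\can(u)\ne w$ with $u\in\neig(w)$. Two distinct representatives are then adjacent exactly when some edge of $\cG$ joins their orbits, so the relation is symmetric. Degrees do not increase, and every representative is within distance $R$ of $\can(r)$.
\end{proof}

As an example, consider a set of atoms, each with a type and a valence given in unary. Let $\cC$ be a nested family of sets of atoms, called \emph{fragments}, which contains the whole set. An \emph{isomer} is a loop-free multigraph on the atoms, whose degrees are the valences, and in which every fragment induces a connected subgraph. Two isomers are \emph{isomorphic} if one is mapped to the other by a permutation that preserves the types, the valences and each fragment.

Bousquet and Mary \cite{BM18} proved that an isomer can be found in polynomial time if one exists. They also proved that any two isomers are joined, through isomers, by at most $(2\eta+1)\delta$ flips $(ab,cd)\to(ac,bd)$. Here $\eta$ is the height of $\cC$ and $\delta$ is the size of the symmetric difference of the two edge multisets. They deduced a polynomial delay algorithm, and raised the question of polynomial space, already for the realisations of a degree sequence.

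\begin{corollary}
The isomers are efficiently listable. If the valences are bounded by a constant, then so are the isomers up to isomorphism.
\end{corollary}

\begin{proof}
Flips are reversible, an isomer admits polynomially many of them, and the diameter is polynomial by \cite{BM18}. This proves the first statement. For the second, colour each atom by its type, its valence and the smallest fragment containing it. The colour-preserving permutations act on the flip graph. Coloured graphs of bounded degree have a canonical labelling computable in polynomial time \cite{BL83}, and parallel edges are handled by subdividing all edges. So Corollary~\ref{cor:quotient} applies.
\end{proof}

In our last two examples, short paths exist but no efficient way of finding them is known.

\begin{corollary}
Let a finite group $\Gamma$ be given by generators. Assume that its elements have unique encodings of polynomial length, with products and inverses computable in polynomial time. Then $\Gamma$ is efficiently listable. So is the orbit of any point, under any action of $\Gamma$ on words of polynomial length that is computable in polynomial time. In particular, this holds for matrix groups over finite fields.
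\end{corollary}

\begin{proof}
Babai \cite{Bab91} gave a randomised polynomial-time algorithm which, except with exponentially small probability, finds elements $\gamma_1,\dots,\gamma_q$ such that every element of $\Gamma$ is a product $\gamma_1^{e_1}\cdots\gamma_q^{e_q}$ with $e_i\in\{0,1\}$. Join each point of the orbit to its images under the $\gamma_i$ and their inverses. This graph is undirected, has degree at most $2q$, and has every vertex within distance $q$ of the initial point. The group itself is the orbit of the identity under left multiplication.
\end{proof}

Finally, for a prime $p\ge5$, there are about $p/12$ supersingular $j$-invariants, and they all lie in $\mathbb{F}_{p^2}$. They are usually generated by a search of the $2$-isogeny graph that stores all of them (see for instance \cite{ACL19}). A parent function of depth polynomial in $\log p$ would give isogenies between arbitrary supersingular curves, which is believed to be infeasible.

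\begin{corollary}
Given one supersingular $j$-invariant in characteristic $p$, all of them can be listed without repetition, with delay and space polynomial in $\log p$, and with error probability at most $1/p$.
\end{corollary}

\begin{proof}
The neighbours of $j$ are the roots of $\Phi_2(j,\cdot)$, where $\Phi_2$ is the second modular polynomial. This polynomial is symmetric and has degree three in each variable. The graph is connected and has diameter $O(\log p)$ \cite{Koh96,Piz90}. We apply Theorem~\ref{thm:main} with $n=2\lceil\log p\rceil$.

The roots are computed by a Las Vegas algorithm, whose sorted answer does not depend on its random choices. We cut each call off after polynomially many trials, and stop the enumeration if a call fails. There are $p\cdot(\log p)^{O(1)}$ calls, so the added error can be made at most $1/p^2$.
\end{proof}

\end{document}
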